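# Lattices with kissing number $2^{n^{1-o(1)}}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct lattices in every large dimension $n$ with $2^{n^{1-o(1)}}$ shortest vectors. The best previous bound was $\exp((2+o(1))\sqrt n)$, and the exponent $1-o(1)$ is optimal. The result holds in the Euclidean norm and in every $\ell_p$ norm with $1<p<\infty$. The proof uses a local membership test to compress a lattice built from a tower of BCH codes without creating new short vectors. As an application, we reduce 3-SAT with $n$ clauses to the approximate Euclidean shortest vector problem in rank $n^{1+o(1)}$.

## 1. Introduction

The kissing number of a lattice is the number of its shortest nonzero vectors. Let $\kappa_p(n)$ be the largest kissing number of a lattice of rank $n$ in the $\ell_p$ norm. The growth of $\kappa_2(n)$ is a classical problem in the geometry of numbers. Reduction modulo twice the lattice gives $\kappa_p(n)\le 2(2^n-1)$ for $1<p<\infty$. All logarithms are to base 2.

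### Previous results

For over sixty years the best lower bound on $\kappa_2(n)$ was $2^{\Theta(\log^2 n)}$, attained by the Barnes–Wall lattices [BW, Le]. An exponential bound claimed by Vlăduţ was retracted after Bennett, Golovnev and Stephens-Davidowitz [BGS] showed that the proof was invalid. In 2026, Laarhoven and Kominers [LK] proved
$$\kappa_2(n)\ge \exp\big((2-o(1))\sqrt n\big).$$
Independently, Bennett, Hhan, Li and Stephens-Davidowitz [BHLS] proved $\kappa_p(n)\ge \exp((1-o(1))\sqrt n)$ for all $p\ge1$, and an exponential bound for $p>2$. See also [DNR]. For $1<p\le 2$, the growth exponent of $\log\kappa_p(n)$ was therefore known only to lie between $1/2$ and $1$.

### New results

We determine this exponent.

**Theorem 1.** For each $1<p<\infty$ there is a constant $C_p$ such that, for all sufficiently large $n$, some full-rank sublattice of $\mathbb Z^n$ has $\ell_p$ kissing number at least
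$$2^{\,n\cdot 2^{-C_p\sqrt{\log n}\,\log\log n}}.$$
In particular,
$$\lim_{n\to\infty}\frac{\log\log\kappa_p(n)}{\log n}=1 .$$

We do not prove the stronger statement $\kappa_2(n)=2^{\Omega(n)}$, which remains open.

In the problem $\gamma$-GapSVP one is given a lattice basis and a number $t$, and must distinguish $\lambda_1^2\le t$ from $\lambda_1^2>\gamma^2t$. Here $\lambda_1$ is the Euclidean length of a shortest nonzero vector.

**Theorem 2.** For some constant $\gamma>1$ there is a bounded-error randomized polynomial-time reduction from 3-SAT with $n$ clauses to $\gamma$-GapSVP in rank $n\cdot2^{O(\sqrt{\log n}\,\log\log n)}$.

Thus an algorithm for Euclidean SVP running in time $2^{n^\alpha}$ gives a randomized algorithm for 3-SAT running in time $2^{n^{\alpha+o(1)}}$. The Euclidean hardness result observed in [BHLS] corresponds to rank quadratic in $n$. Linear rank is known in $\ell_p$ for $p>2$ [AGMZ].

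### Method and credits

Our method is related to the work of Chandrasekaran, Cheraghchi, Gandikota and Grigorescu [CCGG] on local testing of lattices. They test membership by local linear checks, and they analyse lattices built from towers of binary codes one binary digit at a time. Our proof has analogues of both ideas, though none of their theorems is needed as a black box.

Micciancio [Mi] showed that a tower of BCH codes gives a sublattice of $\mathbb Z^K$ with squared minimum greater than $h$ and a coset containing many 0/1 vectors of weight $h$. Adjoining such a coset gives a large kissing number, as in [BHLS, LK]. These constructions need $K$ to be at least of order $h^2$, which is the source of the square root.

We take $K=h^{O(1)}$ and map $\mathbb Z^K$ linearly into dimension $h^{1+o(1)}$. An arbitrary such map may send long vectors to new short vectors. For our map, a local testing theorem shows that every sparse vector in the image has a sparse preimage. The BCH checks can also be evaluated from the image.

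The test compares tables of signed integers on the points, lines and planes of a grid. Such tables go back to Dinur, Kindler, Raz and Safra [DKRS]. Hair and Sahai [HS] use this grid architecture, with lossless projections, to extract a satisfying assignment from a short vector. We prove a version that decomposes the entire vector, and we implement it with tables barely larger than the permitted sparsity. The projections in Section 2 adapt the zig-zag method of Capalbo, Reingold, Vadhan and Wigderson [CRVW]. Lemma 6 is the Frobenius interpolation idea of Parvaresh and Vardy [PV], Umans [Um], and Bhargava, Ghosh, Kumar and Mohapatra [BGKM].

The proof of Theorem 1 is self-contained. Theorem 2 also uses the quasilinear PCP theorem.

## 2. Lossless maps of additive form

Write $|x|_0$ for the size of the support of $x$. A map $\varphi:X\to Y$ of finite sets induces a homomorphism $\varphi_*:\mathbb Z^X\to\mathbb Z^Y$ by summation over fibres.

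A finite indexed family $(\varphi_t)$ of maps on $X$ is **$(W,\delta)$-lossless** if
$$\mathbb E_t|\varphi_t(S)|\ge(1-\delta)|S|\qquad\text{for all }S\subseteq X\text{ with }|S|\le W.$$
Replacing $\varphi_t$ by $\varphi_t\times\mathrm{id}$ preserves this property, as one sees fibre by fibre. Composing a $(W,\delta)$-lossless family with a $(W,\delta')$-lossless family, using independent indices, gives a $(W,\delta+\delta')$-lossless family.

An element of $S$ is *isolated* by $\varphi$ if no other element of $S$ has the same image. At least $2|\varphi(S)|-|S|$ elements are isolated. So a $(W,\delta)$-lossless family isolates at least $(1-2\delta)|S|$ elements on average when $|S|\le W$. In particular,
$$\mathbb E_t|\varphi_{t*}c|_0\ge(1-2\delta)|c|_0\qquad\text{whenever }|c|_0\le W.\tag{1}$$

**Lemma 3.** Let $0<\varepsilon<1$, let $M\ge(3/\varepsilon)^2$ and $K\ge1$ be integers, and let $|B|\le M^{12}$. Then $q=\lceil26/\varepsilon\rceil$ independent uniformly random maps $B\to[KM]$ are $(K,\varepsilon)$-lossless with probability at least $1-2/M$.

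*Proof.* Fix a set of size $j\le K$ and reveal its $qj$ images in turn. Each repeats an earlier value of the same map with conditional probability at most $1/M$. Failure requires at least $v=\lceil\varepsilon qj\rceil$ repeats. This has probability at most
$$\binom{qj}{v}M^{-v}\le\Big(\frac{3}{\varepsilon M}\Big)^v\le M^{-v/2}\le M^{-13j}.$$
Sum over the at most $M^{12j}$ sets and over $j\ge1$. ∎

Let $G=\mathbb F_2^g$ with $g\ge2$. A sequence $(\gamma_i)$ in $G$ has *bias at most $\lambda$* if $|\mathbb E_i\chi(\gamma_i)|\le\lambda$ for every nontrivial character $\chi$. By Hoeffding's inequality and a union bound, a random sequence of length at least $4g/\lambda^2$ has this property with probability at least $1-2^{-g}$.

For such a sequence and $\mu:G\to\mathbb R_{\ge0}$, put $\tilde\mu(y)=\mathbb E_i\,\mu(y+\gamma_i)$. With counting measure on $G$, Fourier expansion gives, for $\mu,\mu'\ge 0$,
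$$\|\tilde\mu\|_2^2\le\frac{\|\mu\|_1^2}{|G|}+\lambda^2\|\mu\|_2^2,\qquad
\langle\mu',\tilde\mu\rangle\le\frac{\|\mu'\|_1\|\mu\|_1}{|G|}+\lambda\|\mu'\|_2\|\mu\|_2.\tag{2}$$

**Proposition 4.** Let $g$ be sufficiently large, $G=\mathbb F_2^g$, and $1\le|B|\le2^g$. There are $q\le2^{O(\log^2g)}$ maps $A_t:B\to G$ such that the maps
$$G\times B\to G,\qquad (z,a)\mapsto z+A_t(a)$$
form a $(|G|/g^4,\ g^{-3})$-lossless family.

*Proof.* Put $\varepsilon=g^{-4}$. We shrink $B$ in several rounds and then remove it.

*A shrinking round.* Suppose $|B|>g^{108}$, and put $M=\lceil|B|^{1/12}\rceil>g^9$. Choose:

- an $(M^6,\varepsilon)$-lossless family $E_t:B\to[M^7]$, by Lemma 3;
- an $(M^9,\varepsilon)$-lossless family $C_{t'}:B\to[M^{10}]$, by Lemma 3;
- a sequence $\gamma_1,\dots,\gamma_{M^7}$ in $G$ of bias at most $M^{-3}$.

We claim that the maps
$$(z,a)\mapsto\big(z+\gamma_{E_t(a)},\ C_{t'}(a)\big)\tag{3}$$
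are $(|G|,3\varepsilon)$-lossless.

Let $S\subseteq G\times B$ with $|S|\le|G|$, and let $\mu(z)$ be the number of elements of $S$ with first coordinate $z$. Split those elements into $\lceil\mu(z)/M^6\rceil$ parts of size at most $M^6$. Given $t$, keep one element of each part for each value that $E_t$ takes on that part. The resulting set $S_t$ satisfies $\mathbb E_t|S_t|\ge(1-\varepsilon)|S|$.

Let $\nu(y)$ count the $(z,a)\in S_t$ with $z+\gamma_{E_t(a)}=y$. Then
$$\nu(y)\le\sum_{i=1}^{M^7}\big\lceil\mu(y+\gamma_i)/M^6\big\rceil\le M^7+M\tilde\mu(y).$$
Since $\|\mu\|_2^2\le M^{12}|S|$, inequality (2) gives $\|\tilde\mu\|_2^2\le2M^6|S|$. If $\nu(y)>M^9$, then $\nu(y)\le2M\tilde\mu(y)$. Hence
$$\sum_{y:\,\nu(y)>M^9}\nu(y)\le M^{-9}\cdot4M^2\|\tilde\mu\|_2^2\le\frac{8|S|}{M}\le\varepsilon|S|.$$
For each other $y$, the at most $M^9$ elements counted by $\nu(y)$ have distinct second coordinates, because $y$ and $a$ determine $z$. So $C_{t'}$ takes at least $(1-\varepsilon)\nu(y)$ values on them on average. The expected size of the image of $S$ under (3) is therefore at least $(1-\varepsilon)(1-2\varepsilon)|S|$. This proves the claim.

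A round uses $g^{O(1)}$ maps and replaces $B$ by a set of size $M^{10}\le|B|^{0.9}$. After $O(\log g)$ rounds we have $|B|\le g^{108}$.

*The last round.* Identify $G$ with the field $\mathbb F_{2^g}$ and $B$ with a subset of it. Take a sequence $(\gamma_t)$ of length $g^{O(1)}$ and bias at most $\lambda=\varepsilon/|B|$. Use the maps $(z,a)\mapsto z+\gamma_ta$.

For $a\ne a'$, the sequence $(\gamma_t(a+a'))_t$ also has bias at most $\lambda$. Let $|S|\le\varepsilon|G|$ and $S_a=\{z:(z,a)\in S\}$. By (2), the expected number of colliding pairs in $S$ is at most
$$\sum_{a\ne a'}\Big(\frac{|S_a||S_{a'}|}{|G|}+\lambda\sqrt{|S_a||S_{a'}|}\Big)\le\frac{|S|^2}{|G|}+\lambda|B||S|\le2\varepsilon|S|.$$
So this round is $(\varepsilon|G|,2\varepsilon)$-lossless.

Compose all the rounds. The total error is $O(\varepsilon\log g)\le g^{-3}$, and there are $g^{O(\log g)}$ maps. In every round, both the shift of the first coordinate and the new second coordinate depend only on the old second coordinate. Each composite therefore has the form $z+A_t(a)$. ∎

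The random choices in this proof all succeed with probability $1-o(1)$ as $g\to\infty$.

## 3. A local test for sparse vectors

Let $m\ge2$, let $T$ be a finite set, and put $X=G\times B^m$. Suppose we have maps $A_{i,t}:B\to G$ for $i\in[m]$ and $t\in T$. Assume that for each $i$ the family $(z,a)\mapsto z+A_{i,t}(a)$, $t\in T$, is $(W,\delta)$-lossless.

A *point*, *line* or *plane* is a word $f\in(T\cup\{*\})^m$ with zero, one or two stars, respectively. For such a word define
$$\varphi_f(z,a_1,\dots,a_m)=\Big(z+\sum_{i:\,f_i\ne*}A_{i,f_i}(a_i),\ \ (a_i)_{i:\,f_i=*}\Big).$$
Its codomain $Y_f$ is $G$, $G\times B$ or $G\times B^2$. All its fibres have the same size.

We say that $f$ *contains* $f'$ if $f'$ is obtained by filling in some stars of $f$. There is then a projection $Y_f\to Y_{f'}$. For each filled position $i$, it adds $A_{i,f'_i}(a_i)$ to the first coordinate and deletes $a_i$. These projections are compatible with composition and carry $\varphi_f$ to $\varphi_{f'}$.

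Consider vectors $x=(x_f)$ with one *table* $x_f\in\mathbb Z^{Y_f}$ for each plane $f$. Call $x$ **consistent** if, for each point or line $f'$, the tables of all planes containing $f'$ have the same pushforward to $Y_{f'}$. Denote that pushforward by $x_{f'}$. For every $c\in\mathbb Z^X$, the vector
$$\Phi(c)=(\varphi_{f*}c)_{f\text{ a plane}}$$
is consistent. For sparse vectors a strong converse holds.

**Theorem 5.** Suppose $\delta\le1/(10m^3)$. If $x$ is consistent and $|x|_0\le W$, then $x=\Phi(c)$ for some $c\in\mathbb Z^X$ with $|c|_0\le|x|_0$.

*Proof.* Let $x\ne0$. We will find $e\in X$ and an integer $\alpha\ne0$ such that $x_f(\varphi_f(e))=\alpha$ for more than half of the planes $f$. Subtracting $\alpha\Phi(\mathbf 1_e)$ then removes one nonzero coordinate from each of those tables and adds at most one to each other table. The result is consistent and has smaller support, so the theorem follows by induction.

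For a point $v$, let $\ell(v,i)$ be the line through $v$ with its star at $i$. For a two-element set $I\subseteq[m]$, let $f(v,I)$ be the plane through $v$ with stars at $I$. For uniform $v\in T^m$, put
$$w=\mathbb E_v|x_v|_0,\qquad w_I=\mathbb E_v|x_{f(v,I)}|_0 .$$

*Step 1: most entries lift uniquely.* An *entry* is a pair $(v,y)$ with $x_v(y)\ne0$. It is *$I$-clean* if $y$ has exactly one preimage in the support of $x_{f(v,I)}$. It is *clean* if it is $I$-clean for every $I$.

The $I$-clean entries at $v$ correspond bijectively to the elements of that support isolated by the projection to $v$. The projections from a plane to its points are $(W,2\delta)$-lossless. Therefore
$$(1-4\delta)w_I\le\mathbb E_v\#\{I\text{-clean entries at }v\}\le w\le w_I.$$
In particular $w>0$. A union bound over $I$ gives
$$\mathbb E_v\#\{\text{clean entries at }v\}\ge(1-2m^2\delta)w.\tag{4}$$
Taking any $I$ containing $i$, we also get
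$$\mathbb E_v|x_{\ell(v,i)}|_0\le w_I\le(1+8\delta)w.\tag{5}$$

*Step 2: a clean entry determines an element of $X$.* Let $(v,y)$ be clean. For each $i$, the element $y$ has a preimage in the support of $x_{\ell(v,i)}$. This preimage is unique, because every such preimage lifts to the support of the table of any plane containing the line. Let $a_i$ be its $B$-coordinate.

Choose $z$ so that $e=(z,a_1,\dots,a_m)$ satisfies $\varphi_v(e)=y$, and put $\alpha=x_v(y)$. Call $(e,\alpha)$ the *label* of the entry. For $f=f(v,\{i,j\})$, the unique preimage of $y$ in the support of $x_f$ has $B$-coordinates $a_i,a_j$, so it equals $\varphi_f(e)$. Thus
$$x_f(\varphi_f(e))=\alpha\quad\text{for every plane }f\text{ containing }v.\tag{6}$$
Similarly, the unique preimage on a line $\ell$ through $v$ is $\varphi_\ell(e)$.

Let $U_{e,\alpha}\subseteq T^m$ be the set of points having a clean entry with label $(e,\alpha)$. Let $\mu_{e,\alpha}$ be its density. Distinct clean entries at one point have distinct labels, so (4) says that
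$$\sum_{e,\alpha}\mu_{e,\alpha}\ge(1-2m^2\delta)w\ge0.9\,w.\tag{7}$$

*Step 3: labels propagate along lines.* Let $v\in U_{e,\alpha}$ and let $v'$ be a point of $\ell=\ell(v,i)$. Suppose that $(v',\varphi_{v'}(e))$ is a clean entry, with label $(e',\alpha')$.

For each $j\ne i$, the plane $f=f(v,\{i,j\})$ contains both points. By (6), both $\varphi_f(e)$ and $\varphi_f(e')$ lie in the support of $x_f$. They project to the same clean entry at $v'$, so they are equal. It follows that $e'=e$ and $\alpha'=\alpha$, and hence $v'\in U_{e,\alpha}$.

So if $v\in U_{e,\alpha}$ and $v'\notin U_{e,\alpha}$, then $\varphi_\ell(e)$ is an element of the support of $x_\ell$ that does not project to a clean entry at $v'$. There are exactly
$$|x_\ell|_0-\#\{\text{clean entries at }v'\}$$
such elements. Each accounts for at most one label at $v$, since it determines the entry at $v$.

Let $v^{(i)}$ be obtained from a uniform $v$ by resampling coordinate $i$. Averaging the last count and using (4) and (5), we get
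$$\sum_{e,\alpha}\Pr\big[v\in U_{e,\alpha},\ v^{(i)}\notin U_{e,\alpha}\big]\le(8+2m^2)\delta w\le4m^2\delta w.\tag{8}$$

*Step 4: some label occurs at most points.* Every $U\subseteq T^m$ of density $\mu$ satisfies
$$\mu(1-\mu)\le\sum_{i=1}^m\Pr[v\in U,\ v^{(i)}\notin U].$$
To see this, change a uniform point into an independent uniform point one coordinate at a time. If the path starts in $U$ and ends outside $U$, then some step leaves $U$.

By (8),
$$\sum_{e,\alpha}\mu_{e,\alpha}(1-\mu_{e,\alpha})\le4m^3\delta w\le0.4\,w.$$
If every $\mu_{e,\alpha}$ were at most $1/2$, the left side would be at least $0.45\,w$ by (7). So some $U_{e,\alpha}$ has density greater than $1/2$. For each $I$, it meets more than half of the planes with stars at $I$. By (6), the pair $(e,\alpha)$ is as required. ∎

## 4. The compression

Fix $1<p<\infty$. Since $2(1-2^{-p})>1$, we can fix $0<\eta\le1/2$ with
$$\frac{1+2\eta}{2(1-2^{-p})}\le1-\eta.\tag{9}$$
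For $p=2$ take $\eta=1/8$. Implied constants may depend on $p$.

Let $r$ be a sufficiently large integer, and set
$$\beta=\lceil\log r\rceil,\qquad m=\Big\lceil\frac{2r}{\eta\beta}\Big\rceil,\qquad u=r+3\beta,\qquad s=r+2+m\beta,$$
$$g=u(r+2),\qquad b=u\beta,\qquad k=us=g+mb,\qquad Q=2^u,\qquad W=2^{r^2}.$$
These parameters satisfy
$$Q>rs2^r,\qquad 2W\le2^g/g^4,\qquad 2r^2/\eta\le k=O(r^2).\tag{10}$$
Let $F=\mathbb F_{2^k}$, an extension of $\mathbb F_Q$ of degree $s$.

**Lemma 6.** There are $\mathbb F_2$-linear maps $\pi_\tau:F\to\mathbb F_Q^r$, for $\tau\in\mathbb F_Q$, with the following property. For every $1\le j<W$ there are functions $\psi_{j,\tau}:\mathbb F_Q^r\to F$ such that
$$e^j=\sum_{\tau\in\mathbb F_Q}\psi_{j,\tau}(\pi_\tau(e))\qquad\text{for all }e\in F.$$

*Proof.* Write $F=\mathbb F_Q(\theta)$ and $d=2^r$. For $0\le i<r$, let $P_{e,i}$ be the polynomial over $\mathbb F_Q$ of degree less than $s$ with $P_{e,i}(\theta)=e^{d^i}$. It depends $\mathbb F_2$-linearly on $e$. Put $\pi_\tau(e)=(P_{e,i}(\tau))_{0\le i<r}$.

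Since $W=d^r$, we can write $j=\sum_{i<r}j_id^i$ with $0\le j_i<d$. The polynomial $\prod_iP_{e,i}^{\,j_i}$ has degree less than $rsd<Q$ and takes the value $e^j$ at $\theta$. Let $L_\tau$ be the Lagrange basis polynomials for the nodes $\mathbb F_Q$. Interpolation gives the identity with $\psi_{j,\tau}(y)=L_\tau(\theta)\prod_iy_i^{j_i}$. ∎

Choose an $\mathbb F_2$-subspace $G\subseteq F$ of dimension $g$ such that $\pi_\tau(G)=\pi_\tau(F)$ for every $\tau$. To find one, take $g$ random elements of $F$. For a fixed $\tau$, their images fail to span $\pi_\tau(F)$ with probability at most $2^{ur-g}=Q^{-2}$, by a union bound over hyperplanes. So they work for all $\tau$ with probability at least $1-1/Q$. Enlarge their span to dimension $g$ if necessary.

Put $B=\mathbb F_2^b$, and split a complement of $G$ into the images of $m$ linear injections $\iota_i:B\to F$. We identify $F$ with $X=G\times B^m$ through $e=z+\sum_i\iota_i(a_i)$. Choose maps $A_i^\tau:B\to G$ with $\pi_\tau(A_i^\tau(a))=\pi_\tau(\iota_i(a))$. Then
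$$\pi_\tau(e)=\pi_\tau\Big(z+\sum_iA_i^\tau(a_i)\Big).\tag{11}$$

Take $A_1,\dots,A_q$ from Proposition 4. By repeating the whole family if necessary, assume $g^3\le q\le 2^{O(\log^2 g)}$. For each $\tau\in\mathbb F_Q$, form the grid of Section 3 with
$$T=\{0,1,\dots,q\},\qquad A_{i,0}=A_i^\tau,\qquad A_{i,t}=A_t\quad(t\ge1).$$
The extra index increases the error by at most $1/(q+1)$. So these families are $(2W,\delta)$-lossless with $\delta=2g^{-3}$. Since $g\ge r^2$ and $m=O(r)$, we have $m^3\delta=o(1)$, and Theorem 5 applies.

Let $\Phi_\tau$ be the map of Section 3 for this grid. From now on, write
$$\Phi=(\Phi_\tau)_{\tau\in\mathbb F_Q}:\mathbb Z^F\to\mathbb Z^N,\qquad \mathcal L=\Phi(\mathbb Z^F).$$
The number $\rho$ of tables and the ambient dimension $N$ satisfy
$$\rho=Q\binom m2(q+1)^{m-2}=2^{O(r\log r)},\qquad N=\rho\,2^{g+2b}=2^{r^2+O(r\log r)}.\tag{12}$$
Here we used $m=O(r/\log r)$ and $\log q=O(\log^2r)$.

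**Proposition 7.**

(a) If $|c|_0\le2W$, then $|\Phi(c)|_0\ge(1-2m\delta)\rho\,|c|_0$.

(b) Every $x\in\mathcal L$ with $|x|_0\le W$ equals $\Phi(c)$ for some $c$ with $|c|_0\le W$.

(c) The homomorphisms $c\mapsto\sum_ec_e$ and $c\mapsto\pi_{\tau*}c$ factor through $\Phi:\mathbb Z^F\to\mathcal L$.

*Proof.* (a) Fix $\tau$ and the positions of the two stars. The corresponding maps $\varphi_f$ are obtained by composing $m-2$ families, each $(2W,\delta)$-lossless. Apply (1) and sum.

(b) Write $x=\Phi(c^\circ)$. By Theorem 5, for each $\tau$ there is $c_\tau$ with $|c_\tau|_0\le W$ and $\Phi_\tau(c_\tau)=\Phi_\tau(c^\circ)$.

The point maps $\varphi_v$ with $v\in\{1,\dots,q\}^m$ are the same in every grid. They form a $(2W,m\delta)$-lossless family, and $\varphi_{v*}c_\tau=\varphi_{v*}c^\circ$ for all $\tau$. Thus all these pushforwards vanish on $c_\tau-c_{\tau'}$, whose support has size at most $2W$. By (1), $c_\tau=c_{\tau'}$. This common vector is the required $c$.

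(c) Every table of $\Phi(c)$ has coordinate sum $\sum_ec_e$. By (11), $\pi_\tau$ factors through the map of the point $(0,\dots,0)$ in grid $\tau$. It therefore factors through the map of any plane containing that point. ∎

For $x=\Phi(c)$, write $\operatorname{mass}(x)=\sum_ec_e$.

## 5. Proof of Theorem 1

Put
$$h=\Big\lfloor\frac{W}{2\rho}\Big\rfloor,\qquad\Delta=(1+2\eta)h,\qquad J_i=\lfloor\Delta/2^{pi}\rfloor\quad(i\ge0).$$
Then $\Delta\le W$, and (12) gives $h\ge2^{r^2-O(r\log r)}$.

### The tower of checks

Fix an $\mathbb F_2$-basis of $F$. For $y\in F$, let $\overline y\in\{0,1\}^k\subset\mathbb Z^k$ be its coordinate vector. For each odd positive integer $j<J_0$, define
$$H_j(e)=\sum_\tau\overline{\psi_{j,\tau}(\pi_\tau(e))}\in\mathbb Z^k,\qquad d_j=\#\{i\ge0:j<J_i\}.$$
Lemma 6 gives $H_j(e)\equiv\overline{e^j}\pmod2$.

Define the *syndrome*
$$\sigma:\mathcal L\to\Gamma=\prod_{j\text{ odd},\ j<J_0}(\mathbb Z/2^{d_j}\mathbb Z)^k,\qquad\sigma(\Phi(c))=\Big(\sum_ec_eH_j(e)\bmod2^{d_j}\Big)_j.$$
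The sum $\sum_ec_eH_j(e)$ depends only on the vectors $\pi_{\tau*}c$. So $\sigma$ is a well-defined homomorphism by Proposition 7(c).

There are $\lfloor J_i/2\rfloor$ odd positive integers below $J_i$. Hence (9) gives
$$\log|\Gamma|=k\sum_{i\ge0}\lfloor J_i/2\rfloor\le\frac{k\Delta}{2(1-2^{-p})}\le(1-\eta)kh.\tag{13}$$

**Lemma 8.** If $x\in\mathcal L$ is nonzero, $\operatorname{mass}(x)=0$ and $\sigma(x)=0$, then $\|x\|_p^p\ge(1+\eta)h\rho$.

*Proof.* If $|x|_0>W$, then $\|x\|_p^p>W\ge2h\rho$. Otherwise Proposition 7(b) gives $x=\Phi(c)$ with $0<|c|_0\le W$. Write $c=2^ic'$, where $c'$ is integral and $S=\{e:c'_e\text{ is odd}\}$ is nonempty.

For odd $j<J_i$ we have $d_j\ge i+1$. So $\sigma(x)=0$ implies $\sum_ec'_eH_j(e)\equiv0\pmod2$, that is,
$$\sum_{e\in S}e^j=0\quad\text{in }F.$$
Repeated squaring extends this identity to all $1\le j<J_i$. It also holds for $j=0$, with $0^0=1$, because $\sum_ec'_e=0$.

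By the Vandermonde determinant, any $J_i$ or fewer of the vectors $(e^j)_{0\le j<J_i}$, for distinct $e$, are linearly independent. Therefore $|S|\ge J_i+1>\Delta/2^{pi}$. This also holds when $J_i=0$, since $S$ is nonempty.

Proposition 7(a), applied to $c'$, now gives
$$\|x\|_p^p\ge2^{pi}|\Phi(c')|_0\ge2^{pi}(1-2m\delta)\rho|S|\ge(1-2m\delta)(1+2\eta)h\rho\ge(1+\eta)h\rho$$
for large $r$. ∎

### A syndrome shared by many vectors

Call an $h$-element set $S\subseteq F$ *separated* if each of the $\rho$ table maps is injective on $S$. Then $\Phi(\mathbf 1_S)$ is a 0/1 vector of mass $h$ with exactly $h\rho$ ones. Distinct separated sets give distinct vectors, by Proposition 7(a).

Call $\xi\in\Gamma$ *rich* if at least $2^h$ separated sets satisfy $\sigma(\Phi(\mathbf 1_S))=\xi$.

**Lemma 9.** A rich syndrome exists.

*Proof.* Choose $e_1,\dots,e_h$ in turn. At each step choose uniformly among the elements that collide with no earlier element under any table map. Each table map has $2^{g+2b}$ fibres of equal size. So the fraction of $F$ excluded at any step is at most $h\rho/2^{g+2b}\le1/2$.

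The resulting set $S$ is separated, and any given set is produced with probability at most $h!\,2^{-(k-1)h}$. By (10) and (13), the probability that $\sigma(\Phi(\mathbf 1_S))$ is not rich is at most
$$|\Gamma|\cdot2^h\cdot h!\,2^{-(k-1)h}\le2^{h(2+\log h-\eta k)}\le2^{h(2-r^2)}=o(1).\qquad∎$$

### The lattice

Fix a rich $\xi$ and define
$$\Lambda=\big\{x\in\mathcal L:\ \operatorname{mass}(x)=\nu h\ \text{ and }\ \sigma(x)=\nu\xi\ \text{ for some }\nu\in\mathbb Z\big\}.$$
This is a subgroup of $\mathbb Z^N$. Call $\nu$ the *level* of $x$. Each table of a vector of level $\nu$ has integer entries summing to $\nu h$. Together with Lemma 8, this shows that every nonzero $x\in\Lambda$ satisfies
$$\|x\|_p^p\ge\begin{cases}|\nu|\,h\rho&\text{if }\nu\ne0,\\ (1+\eta)h\rho&\text{if }\nu=0.\end{cases}\tag{14}$$
Since $\xi$ is rich, $\Lambda$ contains at least $2^h$ distinct 0/1 vectors of level 1 with $\|x\|_p^p=h\rho$. By (14), all of them are shortest vectors.

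For any $n\ge N$, regard $\Lambda$ as a subgroup of $\mathbb Z^n$. Only finitely many $v\in\mathbb Z^n\setminus\Lambda$ have $\|v\|_p^p\le h\rho$. Since $\mathbb Z^n/\Lambda$ is a finitely generated abelian group, there is a positive integer $P$ such that none of them lies in $\Lambda+P\mathbb Z^n$. This full-rank lattice has the same shortest vectors as $\Lambda$.

Finally, fix $C$ such that, for all large $r$,
$$\log N\le r^2+Cr\log r,\qquad\log h\ge r^2-Cr\log r.\tag{15}$$
Given a large $n$, take the largest $r$ with $r^2+Cr\log r\le\log n$. Then $N\le n$ and $r\le\sqrt{\log n}$. Maximality gives $\log n\le r^2+O(r\log r)$. Therefore
$$\log h\ge\log n-O\big(\sqrt{\log n}\,\log\log n\big).$$
This proves the lower bound in Theorem 1. The limit follows from $\kappa_p(n)\le2(2^n-1)$. ∎

## 6. Proof of Theorem 2

We use the quasilinear PCP theorem of Ben-Sasson and Sudan [BS] and Dinur [Di] in the following form. There are a constant $0<\varepsilon_0\le1$ and a polynomial-time map from 3-CNF formulas with $n$ clauses to 3-CNF formulas with $n'$ clauses, where $n\le n'\le n(\log n)^{O(1)}$. Satisfiable formulas map to satisfiable formulas. If the input is unsatisfiable, every assignment violates at least $\varepsilon_0n'$ clauses of the output.

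**Encoding the formula.** For each clause of the output formula, introduce a block of integer coordinates indexed by the satisfying assignments of that clause. There are $D\le7n'$ coordinates in total. Call $y\in\mathbb Z^D$ a *solution of level $\nu$* if:

- every block sums to $\nu$;
- for each variable, the sum of the coordinates that set it to true is the same in all blocks involving it.

If the formula is satisfiable, there is a solution $y^*$ of level 1 with $\|y^*\|_2^2=n'$.

In any solution of level 1, the blocks that are standard basis vectors agree on shared variables, so their clauses can be satisfied simultaneously. Every other block has squared norm at least 2. Thus, if the formula is unsatisfiable, every solution of level $\pm1$ has squared norm at least $(1+\varepsilon_0)n'$.

**The reduction.** Take $p=2$ and $\eta=1/8$. Let $r$ be the least sufficiently large integer with $2^{r^2-Cr\log r}\ge n'r^3$. By (15),
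$$h\ge n'r^3,\qquad N\le n\cdot2^{O(\sqrt{\log n}\,\log\log n)}.$$
Construct $\Lambda$ by making the random choices in Proposition 4, Section 4 and Lemma 9. They all succeed with probability $1-o(1)$. Since $|F|=2^{O(r^2)}=n^{O(1)}$, all the maps can be tabulated in polynomial time.

Choose a prime $P$ with $W<P\le2W$ and a uniformly random matrix $R\in\mathbb F_P^{D\times N}$. Put $\omega=\lfloor\sqrt{h\rho/(16n')}\rfloor\ge1$, so that $h\rho/64\le\omega^2n'\le h\rho/16$. Output the lattice
$$\Lambda'=\{(x,\omega y):\ x\in\Lambda,\ \ y\text{ is a solution of the same level as }x,\ \ y\equiv Rx\!\!\pmod P\}$$
and the threshold $t=h\rho+\omega^2n'\le\frac{17}{16}h\rho$.

The rank is at most $N+D$. The lattice is a linear image of the set of integer solutions $(c,\nu,y)$ to polynomially many linear equations and congruences. A basis can therefore be computed in polynomial time.

**Completeness.** The lattice $\Lambda$ has at least $2^h$ shortest 0/1 vectors of level 1. Distinct nonzero 0/1 vectors are pairwise linearly independent over $\mathbb F_P$. Their images under $R$ are therefore uniform and pairwise independent.

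Since $D\log P\le7n'(r^2+1)$ and $h\ge n'r^3$, we have $2^h\ge100P^D$. By Chebyshev's inequality, with probability at least $0.99$ one of these vectors satisfies $Rx\equiv y^*$. Then $(x,\omega y^*)\in\Lambda'$ has squared norm $t$.

**Soundness.** Suppose the formula is unsatisfiable, and let $(x,\omega y)\in\Lambda'$ be nonzero, of level $\nu$. We use (14).

- If $|\nu|\ge2$, its squared norm is at least $2h\rho$.
- If $|\nu|=1$, its squared norm is at least $h\rho+(1+\varepsilon_0)\omega^2n'\ge t+\varepsilon_0h\rho/64$.
- If $\nu=0$ and $x\ne0$, its squared norm is at least $\frac98h\rho$.
- If $x=0$, then $y$ is a nonzero vector in $P\mathbb Z^D$, so the squared norm is at least $P^2\ge2h\rho$.

In every case the squared norm is at least $(1+\varepsilon_0/68)\,t$. Theorem 2 follows for any $\gamma$ with $1<\gamma^2<1+\varepsilon_0/68$. ∎
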